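\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{defin}{\medskip\noindent{\it Definition:\/} }{\medskip}

\title[Large $n$ limit of polynomial ensembles]
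{Large $n$ limit of polynomial ensembles: optimal rigidity and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $n$ random points on the real line with a joint density of the form
\[ \frac{1}{Z_n}\prod_{i<j}(x_j-x_i)\,\det[f_j(x_i)]. \]
This class contains random matrices with external source for every potential
and every source, the two-matrix model, products of Ginibre matrices, and all
multiple orthogonal polynomial ensembles. Without any regularity of the functions
$f_j$ we prove that the trace of the resolvent at $z$ has Gaussian tails and
variance at most $1/(4(\Im z)^2)$, which is sharp. Under a moment condition,
the points lie within $O(\log n)$ spacings of the zeros of the average
characteristic polynomial, up to an arbitrarily high power of $1/n$. We then
show that the sine processes are the only translation invariant limits of such
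ensembles. Moreover, the sine kernel describes the local correlations outside a
set of vanishing measure as soon as a displacement of order $1/n$ cannot be
detected with certainty. The main step is a Koebe distortion theorem for
averaged ratios of characteristic polynomials.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Random matrices with external source}
The random matrix model with potential $V$ and external source $A$ is the
probability measure
\begin{equation}\label{source}
 \frac{1}{Z_n}e^{-n\Tr(V(M)-AM)}\,dM
\end{equation}
on Hermitian matrices of size $n$. Suppose that $V(x)=x^2/2$ and that $A$ has two
eigenvalues $\pm a$. For this case Bleher and Kuijlaars completed in \cite{BK3} a
Riemann-Hilbert analysis of the large $n$ limit, which ends with the Pearcey kernel
of Br\'ezin and Hikami \cite{BH} and Tracy and Widom \cite{TW}. They chose that
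method because it does not need a double integral for the correlation kernel, so that
it might reach a general $V$.

The program has since been carried out for sources with a lot of structure, such as two
opposite eigenvalues with an even polynomial potential \cite{BDK} and equispaced
eigenvalues \cite{CW}. See \cite{MFS} for the global regime with two eigenvalues
and a general polynomial potential. In general the size of the Riemann-Hilbert problem
grows with the number of distinct eigenvalues of $A$, and every
model asks for its own Riemann surface.

In this paper we ask what follows from the algebraic form of the eigenvalue density
alone. It turns out that this form forces optimal rigidity, and that very little has to
be added to it in order to obtain the sine kernel.

\subsection{Polynomial ensembles}
Write $\Delta(x)=\prod_{i<j}(x_j-x_i)$.

\begin{defin}
A \emph{polynomial ensemble} is a probability measure on $\R^n$ of the form
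\begin{equation}\label{PE}
 \frac{1}{Z_n}\,\Delta(x)\,\det[f_j(x_i)]_{i,j=1}^n\prod_{i=1}^n d\nu(x_i),
\end{equation}
where $\nu$ is a $\sigma$-finite Borel measure on $\R$ and $f_1,\dots,f_n$ are real
functions with $\int(1+|x|)^{n-1}|f_j|\,d\nu<\infty$.
\end{defin}

The name is due to Kuijlaars and Stivigny \cite{KS}. The measure $\nu$ may be discrete
or singular, and all data may depend on $n$. The eigenvalues of (\ref{source})
are a polynomial ensemble, with the functions $x^ke^{-n(V(x)-ax)}$, where $a$
is an eigenvalue of $A$ and $k\ge0$ is less than its multiplicity \cite{BK1}.
Other examples are the eigenvalues of either matrix in the two-matrix model, the
Muttalib-Borodin ensembles, the squared singular values of products of complex Ginibre
matrices \cite{KS}, and all multiple orthogonal polynomial ensembles \cite{Kui}.

Let $\HH$ be the open upper half-plane. We put
\[ D(z)=\prod_{j=1}^n(z-x_j),\qquad G(z)=\sum_{j=1}^n\frac{1}{z-x_j},\qquad
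   N(z)=\sum_{j=1}^n\arg(z-x_j), \]
where in the last sum $z\in\HH$ and the arguments are in $(0,\pi)$. Thus
$\pi^{-1}N(x+i\eta)$ is the number of points to the right of $x$, smoothed
on the scale $\eta$.

\subsection{Rigidity}
A complex random variable $X$ is called \emph{subgaussian with parameter $\sigma$} if
\[ \E\, e^{\Re \la(X-\E X)}\le e^{\sigma^2|\la|^2/2}\qquad\text{for all }\la\in\C . \]
We write $\Cov(X,Y)=\E X\bar Y-\E X\,\E\bar Y$ and $\Var X=\Cov(X,X)$.

\begin{theo}\label{thm:conc}
The following hold for every polynomial ensemble and all $z,w\in\HH$.
\begin{enumerate}
\item[(a)] $G(z)$ is subgaussian with parameter $1/(2\Im z)$, and
\begin{equation}\label{varbound}
 \Var G(z)\le\frac{1}{4(\Im z)^2}.
\end{equation}
\item[(b)] $N(z)-N(w)$ is subgaussian with parameter $\sigma(z,w)$, where
\begin{equation}\label{defsigma}
 \sigma(z,w)^2=\log\frac{|z-\bar w|^2}{4\,\Im z\,\Im w}.
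\end{equation}
\end{enumerate}
\end{theo}

For every $n$ and $z$ there is an ensemble with equality in (\ref{varbound}), see
Section \ref{sec:cauchy}. Part (a) is a local law with the optimal error, valid on all scales:
\[ \PP\left(\frac1n|G(z)-\E G(z)|\ge\frac{t}{n\Im z}\right)\le 4e^{-t^2},\qquad t>0. \]
It also shows that smooth linear statistics have bounded fluctuations on every scale.

\begin{cor}\label{cor:lin}
There is an absolute constant $C$ with the following property. For every polynomial
ensemble, $f\in C_c^2(\R)$, $x\in\R$ and $\eta>0$, the sum $\sum_jf((x_j-x)/\eta)$ is
subgaussian with parameter $C(\|f\|_1+\|f'\|_1+\|f''\|_1)$.
\end{cor}

The next theorem says where the points are. It involves the average characteristic
polynomial $P(z)=\E D(z)$, which for (\ref{source}) is the multiple orthogonal
polynomial of type II \cite{BK1}.

\begin{theo}\label{thm:rigid}
Consider a polynomial ensemble with $\E\prod_j(1+|x_j|)<\infty$.
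\begin{enumerate}
\item[(a)] The zeros $\gamma_1\le\dots\le\gamma_n$ of $P$ are real, and
\begin{equation}\label{PG}
 \left|\frac{P'(z)}{P(z)}-\E G(z)\right|\le\frac{7}{2\Im z},\qquad z\in\HH .
\end{equation}
\item[(b)] Let $n\ge2$, $K\ge1$ and $\E\sum_j|x_j|\le n^K$. With probability at least
$1-n^{-K}$ the ordered points $x_{(1)}\le\dots\le x_{(n)}$ satisfy
\begin{equation}\label{rigid}
 \gamma_{k-m}-n^{-K}\le x_{(k)}\le\gamma_{k+m}+n^{-K},\qquad k=1,\dots,n.
\end{equation}
Here $m=\lceil CK\log n\rceil$ with an absolute constant $C$, and
$\gamma_j=-\infty$ for $j<1$, $\gamma_j=+\infty$ for $j>n$.
\end{enumerate}
\end{theo}

The estimate (\ref{rigid}) adapts itself to the local spacing. So one statement covers the
bulk, soft and hard edges, the cusp of \cite{BK3}, and any other critical point. The order
$\log n$ cannot be improved even for the Gaussian unitary ensemble, by a theorem of
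Claeys, Fahs, Lambert and Webb \cite{CFLW}. For (\ref{source}) with a polynomial $V$ and
$\|A\|$ bounded by a power of $n$, the moment condition in (b) follows from the identity
$\E\Tr M(V'(M)-A)=n$.

Estimates of this strength were known for regular models. We mention \cite{CFLW} for
one-cut unitary ensembles, the optimal local law of Bourgade, Mody and Pain \cite{BMP} for
one-cut $\beta$-ensembles, and Charlier's work \cite{Cha} on a family of
Muttalib-Borodin ensembles. For orthogonal polynomial ensembles, whose kernel is
self-adjoint, Breuer and Duits \cite{BD1} proved general concentration
inequalities. The kernel of (\ref{PE}) is an oblique projection. Here the
general results on fluctuations, due to Hardy \cite{Ha1,Ha2}, Breuer and Duits \cite{BD2},
and Duits, Fahs and Kozhan \cite{DFK}, assume control of recurrence
coefficients. Hardy \cite{Ha1} used such an assumption to show that the points and the zeros of
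$P$ have the same limiting distribution. By Theorems \ref{thm:conc}(a) and
\ref{thm:rigid}(a), the difference of the two normalized counting measures tends vaguely to
zero, almost surely, for every sequence of polynomial ensembles with
$\E\prod_j(1+|x_j|)<\infty$.

\subsection{Universality}
The sine process with intensity $\rho\ge0$ is the determinantal point process with kernel
\[ K_\rho(u,u')=\frac{\sin\pi\rho(u-u')}{\pi(u-u')}. \]
For $\rho=0$ it is empty. An affine image of a polynomial ensemble is a polynomial
ensemble, so the following characterization applies to scaling limits at any point and on
any scale.

\begin{theo}\label{thm:sine}
Suppose that a sequence of polynomial ensembles converges in law, in the vague topology,
to a locally finite point process $\cX$. Then $\cX$ is a sine process if and only if its law
is translation invariant.
\end{theo}

Some hypothesis is needed to get the sine kernel, since (\ref{PE}) may live on the lattice
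$n^{-1}\mathbb Z$. In that case a displacement of the points by a fraction of $1/n$ can
be detected with certainty. Our last theorem says that this is the only obstruction.

\begin{defin}
Let $\PP_n$ be a probability measure on $\R^n$ for each $n$, and let $I$ be a compact
interval. The sequence $(\PP_n)$ is \emph{movable on $I$} if there is a Lipschitz
function $v:\R\to\R$, positive on $I$, such that for arbitrarily small $s>0$,
\begin{equation}\label{movable}
 \limsup_{n\to\infty}\ \sup_{\Omega}\,|\PP_n(\Omega)-\PP_n^s(\Omega)|<1 .
\end{equation}
Here $\PP_n^s$ is the law of the points $x_j+\frac sn v(x_j)$, and $\Omega$ runs over the
Borel sets.
\end{defin}

The total variation distance in (\ref{movable}) need not be small. It only has to stay
away from its largest possible value.

\begin{theo}\label{thm:univ}
Let $(\PP_n)$ be a sequence of polynomial ensembles which is movable on $I$, and suppose that
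$\frac1n\E\sum_j\delta_{x_j}$ converges vaguely to $\mu$.
\begin{enumerate}
\item[(a)] In the interior of $I$ the measure $\mu$ has a density $\rho$.
\item[(b)] For every $k\ge1$ and $\varphi\in C_c(\R^k)$,
\begin{multline}\label{univ}
 \E\sum_{j_1,\dots,j_k\text{ distinct}}
 \varphi\big(n(x_{j_1}-x),\dots,n(x_{j_k}-x)\big)\\
 \longrightarrow\int_{\R^k}\varphi(u)\det\big[K_{\rho(x)}(u_a,u_b)\big]_{a,b=1}^k\,du
\end{multline}
as functions of $x\in I$, in Lebesgue measure.
\item[(c)] Let $\eta_n\to0$ and $n\eta_n\to\infty$. The random analytic functions
\[ \xi_n(z)=\eta_n(G-\E G)(x+\eta_nz),\qquad z\in\HH, \]
are tight. Every subsequence has a further subsequence along which, for almost every
$x\in I$ with $\rho(x)>0$, every limit point $\xi$ is a centered Gaussian function with
\begin{equation}\label{mesocov}
\begin{aligned}
 \E\,\xi(z)\overline{\xi(w)}&=-\frac{1}{(z-\bar w)^2},\\
 \E\,\xi(z)\xi(w)&=\partial_z\partial_w\log\frac{\omega(z)-\omega(w)}{z-w},
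\end{aligned}
\end{equation}
for some univalent meromorphic function $\omega$ on $\HH$.
\end{enumerate}
\end{theo}

The convergence to $\mu$ always holds along a subsequence. Movability is easy to check, as
the following list shows.

\begin{cor}\label{cor:ex}
Let $V$ be $C^2$ and let $V_0$ be Lipschitz in a neighborhood of $I$. Elsewhere they are
arbitrary, as long as the ensembles exist. The following polynomial ensembles are movable on $I$,
so that Theorem {\rm\ref{thm:univ}} applies to them.
\begin{enumerate}
\item[(i)] The eigenvalues of {\rm(\ref{source})} for any sequence of sources, bounded or not,
and those of $M_1$ in the two-matrix model $e^{-n\Tr(V(M_1)+W(M_2)-\tau M_1M_2)}$ for
any $W$ and $\tau$.
\item[(ii)] The Muttalib-Borodin ensembles $\Delta(x)\Delta(x^\theta)\prod_je^{-nV(x_j)-V_0(x_j)}$
on $(0,\infty)$, with $\theta>0$ and $I\subset(0,\infty)$.
\item[(iii)] Angelesco ensembles, and Nikishin ensembles with decreasing multi-indices. Here $I$
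is interior to an interval of orthogonality on which the (first) weight is $e^{-nV-V_0}$.
\item[(iv)] The squared singular values of $Y_r\cdots Y_1X$, with $I\subset(0,\infty)$. Here
the $Y_j$ are independent complex Ginibre matrices of size $n$, $r=r(n)\ge1$ is arbitrary, and
$X$ is any invertible deterministic matrix.
\end{enumerate}
\end{cor}

For orthogonal polynomial ensembles, the idea that the sine kernel follows from soft
information and the theory of entire functions is due to Lubinsky \cite{Lu1,Lu2}. His arguments
use the positivity of the Christoffel-Darboux kernel. Other polynomial ensembles have mostly been
treated one model at a time, as in \cite{BDK,CW,LWZ}. A different characterization
of the sine process, by its loop equations, was recently found by Bourgade and Huang \cite{BoH}.

We point out what is not proved. In Theorem \ref{thm:univ}(b) we do not average over $x$, but we
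do not obtain the limit at a prescribed $x$ either. At edges and cusps we prove rigidity, and we do
not identify the limiting kernels. Finally, we do not determine $\omega$ in (\ref{mesocov}). For
the Gaussian unitary ensemble it is $\omega(z)=z$.

\subsection{Method of proof}
We work throughout with the averaged ratio
\begin{equation}\label{defR}
 R(z,w)=\E\,\frac{D(z)}{D(w)},\qquad z\in\C,\quad w\in\C\setminus\R .
\end{equation}
All averages of products of such ratios are determinants in $R$. This is the Giambelli
property of Borodin, Olshanski and Strahov \cite{BOS}, which Akemann,
Strahov and W\"urfel \cite{ASW} established for polynomial ensembles. In Section \ref{sec:ratios} we evaluate the identity at complex conjugate
points, where the positivity of (\ref{PE}) turns it into inequalities. In Section
\ref{sec:zerofree} we show that certain complex multiplicative statistics have nonzero mean.
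These two facts give Theorem \ref{thm:conc} in Section \ref{sec:conc}.

The main step is in Section \ref{sec:koebe}. A logarithmic derivative of $R$ is univalent
in a hyperbolic disk of fixed size, and it does not take the same values again anywhere in $\HH$.
This leads to a distortion estimate with an absolute constant. We deduce Theorem
\ref{thm:rigid} from it in Section \ref{sec:rigid} and Theorem \ref{thm:sine} in Section
\ref{sec:limits}. Together with Makarov's inequality for Bloch functions \cite{Mak}, the
estimate also shows that most pairs of distant windows are almost uncorrelated (Section
\ref{sec:decay}). So if translation invariance fails in a positive fraction of the windows,
then a displacement can be detected with certainty. This proves Theorem \ref{thm:univ} in
Section \ref{sec:univ}. Corollary \ref{cor:ex} is proved in Appendix \ref{app}.

\section{Ratios of characteristic polynomials}\label{sec:ratios}

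\subsection{The determinantal identity}
For a bounded measurable $g:\R\to\C$, Andr\'eief's formula gives
\begin{equation}\label{andreief}
 \E\prod_{j=1}^ng(x_j)=
 \frac{\det\left[\int x^{i-1}g f_j\,d\nu\right]_{i,j=1}^n}
      {\det\left[\int x^{i-1}f_j\,d\nu\right]_{i,j=1}^n},
\end{equation}
and the denominator is $Z_n/n!\ne0$. If $g$ is bounded and positive, then we may multiply (\ref{PE}) by
$\prod_jg(x_j)$ and normalize. The result is the polynomial ensemble with the functions $gf_j$.
We call this operation \emph{tilting}.

The function $R(z,w)$ is a polynomial in $z$ and it is analytic in $w$. It satisfies $R(w,w)=1$ and
$R(\bar z,\bar w)=\overline{R(z,w)}$. We include a short proof of the
identity from \cite{ASW,BOS}, since we use it for general $\nu$.

\begin{prop}\label{prop:fay}
For distinct points $z_1,\dots,z_k\in\C$ and $w_1,\dots,w_k\in\C\setminus\R$,
\begin{equation}\label{fay}
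 \det\left[\frac{1}{z_a-w_b}\right]_{a,b=1}^k\E\prod_{a=1}^k\frac{D(z_a)}{D(w_a)}
 =\det\left[\frac{R(z_a,w_b)}{z_a-w_b}\right]_{a,b=1}^k .
\end{equation}
\end{prop}

\begin{proof}
The denominator in (\ref{andreief}) is not zero. So for $w\notin\R$ there is a unique function
\[ u_w(x)=\frac1{x-w}+\text{a polynomial of degree less than }n \]
with $\int u_wf_j\,d\nu=0$ for all $j$. Apply the $n+k$ functionals
$u\mapsto\int uf_j\,d\nu$ and $u\mapsto u(z_a)$ to the $n+k$ functions $x^{i-1}$ and $(x-w_b)^{-1}$.
We compute the determinant of the resulting matrix in two ways.

First replace $(x-w_b)^{-1}$ by $u_{w_b}$. The determinant does not change, and the matrix
becomes block triangular. Its value is $\det[\int x^{i-1}f_j\,d\nu]\det[u_{w_b}(z_a)]$.

Alternatively, replace $x^{i-1}$ by $x^{i-1}g(x)$, where $g(x)=\prod_a(z_a-x)/(w_a-x)$.
The difference is a combination of lower powers of $x$ and of the functions $(x-w_b)^{-1}$, so again
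the determinant does not change. Since $g(z_a)=0$, its value is
$\det[\int x^{i-1}gf_j\,d\nu]\det[(z_a-w_b)^{-1}]$.

By (\ref{andreief}) the left-hand side of (\ref{fay}) is therefore $\det[u_{w_b}(z_a)]$. The case $k=1$ gives
\begin{equation}\label{uw}
 u_w(z)=\frac{R(z,w)}{z-w},
\end{equation}
and (\ref{fay}) follows.
\end{proof}

For $k=2$ and $R_{ab}=R(z_a,w_b)$ the identity reads
\begin{equation}\label{fay2}
\begin{gathered}
 \E\,\frac{D(z_1)D(z_2)}{D(w_1)D(w_2)}=(1-q)R_{11}R_{22}+qR_{12}R_{21},\\
 q=\frac{(z_1-w_1)(z_2-w_2)}{(z_1-z_2)(w_1-w_2)}.
\end{gathered}
\end{equation}
By continuity it holds whenever $z_1\ne z_2$ and $w_1\ne w_2$.

\subsection{Conjugate points}
For $z\in\HH$ we introduce the unimodular random variable
\[ B(z)=\frac{D(z)}{D(\bar z)}=e^{2iN(z)}. \]

\begin{lem}\label{lem:conj}
Let $z,w\in\HH$ and $\sigma=\sigma(z,w)$. Then
\begin{align}
 \Cov(G(z),G(w))&=\frac{R(z,\bar w)R(\bar w,z)-1}{(z-\bar w)^2},\label{covG}\\
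 \Cov(B(z),B(w))&=e^{-\sigma^2}\left(R(z,w)\overline{R(w,z)}-\E B(z)\,\overline{\E B(w)}\right),
 \label{covB}\\
 \E\left|\frac{D(z)}{D(w)}\right|^2&\le e^{\sigma^2}|R(z,w)|^2.\label{reverse}
\end{align}
In addition, $R(z,w)\ne0$ and
\begin{equation}\label{HB}
 |R(z,\bar w)|=|R(\bar z,w)|\le|R(z,w)|.
\end{equation}
\end{lem}

\begin{proof}
Subtract $R_{11}R_{22}$ from both sides of (\ref{fay2}), divide by $(z_1-w_1)(z_2-w_2)$, and let
$z_1\to w_1=z$ and $z_2\to w_2=\bar w$. This gives (\ref{covG}).

The choice $(z_1,w_1,z_2,w_2)=(z,\bar z,\bar w,w)$ has $q=e^{-\sigma^2}$ and gives (\ref{covB}).
The choice $(z,w,\bar z,\bar w)$ has $q=1-e^{\sigma^2}\le0$ and $R_{12}R_{21}=|R(z,\bar w)|^2$, and so
it gives (\ref{reverse}).

The left-hand side of (\ref{reverse}) is positive. Hence the polynomial $R(\cdot,w)$ has no zeros in $\HH$,
and (\ref{HB}) follows by factoring it.
\end{proof}

For $w=z$ the formula (\ref{covG}) becomes
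\begin{equation}\label{varid}
 \Var G(z)=\frac{1-|\E B(z)|^2}{4(\Im z)^2},
\end{equation}
which already proves (\ref{varbound}).

\subsection{The Cauchy ensemble}\label{sec:cauchy}
Take $f_j(x)=x^{j-1}(x^2+L^2)^{-n}$ with $L>0$, and let $\nu$ be Lebesgue measure. Then
\begin{equation}\label{cauchy}
 R(z,w)=\left(\frac{z+iL}{w+iL}\right)^n,\qquad w\in\HH .
\end{equation}
Indeed, the right-hand side divided by $z-w$ has the form required of $u_w(z)$. Its
integrals against the $f_j$ vanish, as one sees by closing the contour in the lower half-plane.
So (\ref{cauchy}) follows from (\ref{uw}).

In particular $\E B(iL)=0$, and equality holds in (\ref{varbound}) at $z=iL$. This
ensemble is the stereographic image of the circular unitary ensemble. So if $L=n/(\pi\rho)$ and
$n\to\infty$, then it converges to the sine process with intensity $\rho$, see \cite{For}.

\section{A zero-free region}\label{sec:zerofree}

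The following proposition is of Lee-Yang type. Its proof adapts the classical count of sign changes for
Chebyshev systems to complex weights.

\begin{prop}\label{prop:LY}
Let $\phi:\R\to\R$ be a $C^1$ function with
\[ \int_\R|\phi'(x)|\,dx<2\pi\qquad\text{and}\qquad\phi(-\infty)=\phi(+\infty). \]
Then $\E\prod_jg(x_j)e^{i\phi(x_j)}\ne0$ for every polynomial ensemble and every bounded positive
measurable $g$.
\end{prop}

\begin{proof}
By tilting we may assume that $g=1$. Suppose that the expectation is zero. By (\ref{andreief}) there is a
complex polynomial $Q\ne0$ of degree less than $n$ such that
\begin{equation}\label{orth}
 \int Qe^{i\phi}f_j\,d\nu=0,\qquad j=1,\dots,n.
\end{equation}
Write $Q=Q_0Q_1$, where $Q_0$ is monic with real zeros only, and $Q_1$ has degree $m$ and no real zeros. Then
$Q_1e^{i\phi}=|Q_1|e^{i\psi}$ with a $C^1$ function $\psi$. Every zero of $Q_1$ contributes to $\psi$ a
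monotone function with total change $\pm\pi$. Therefore
\begin{equation}\label{psi}
 \int|\psi'|\,dx<(m+2)\pi,\qquad\psi(+\infty)-\psi(-\infty)\equiv m\pi\pmod{2\pi}.
\end{equation}

Let $k(t)$ be the number of real zeros of $\sin(\psi-t)$. By the area formula,
$\int_0^\pi k(t)\,dt=\int|\psi'|\,dx$. Hence $k(t)<m+2$ on a set of positive measure. By Sard's theorem this
set contains a $t$ for which all zeros of $\sin(\psi-t)$ are simple and the limits at $\pm\infty$ are
not zero. For this $t$ the second relation in (\ref{psi}) shows that $k(t)\equiv m\pmod2$. Thus
$m-k(t)$ is even and nonnegative.

It follows that there is a real polynomial $p$ of degree $m$ whose real zeros are simple and coincide
with those of $\sin(\psi-t)$. With the right sign of $p$, the function
\[ h=\frac{|Q_1|\sin(\psi-t)}{p} \]
is continuous, positive and bounded. Multiply (\ref{orth}) by $e^{-it}$ and take imaginary
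parts. We find $\int Q_0p\,hf_j\,d\nu=0$ for all $j$, and $Q_0p$ is a nonzero polynomial of degree less than $n$.
By (\ref{andreief}) this means that $\E\prod_jh(x_j)=0$, which is impossible since $h>0$.
\end{proof}

To apply the proposition we use the Poisson kernel
\[ p_z(x)=\frac{d}{dx}\arg(z-x)=\frac{\Im z}{|z-x|^2},\qquad\int_\R p_z\,dx=\pi,\qquad z\in\HH . \]
Harnack's inequality says that
\begin{equation}\label{harnack}
 p_w<2p_z\qquad\text{if}\quad\left|\frac{w-z}{w-\bar z}\right|<\frac13 .
\end{equation}

\section{Proof of Theorem \ref{thm:conc}}\label{sec:conc}

Let $S=\sum_jf(x_j)$ with $f$ real and bounded, and let $\Lambda(t)=\log\E e^{tS}$. Then $\Lambda''(t)$
is the variance of $S$ in a tilted ensemble. So if $\Var S\le\sigma^2$ for \emph{every} polynomial
ensemble, then $S$ is subgaussian with parameter $\sigma$ for every polynomial ensemble.

\subsection{Proof of part (a)}
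By (\ref{varid}), the variance of $S=\Re\la G(z)$ is at most $|\la|^2/(4(\Im z)^2)$. Part (a)
follows from the remark just made.

\subsection{Proof of part (b)}
Let $S=N(z)-N(w)$ and $\sigma=\sigma(z,w)$. We have to show that $\Var S\le\sigma^2$.

Put $X=D(z)/D(w)=|X|e^{iS}$, and let $\E'$ refer to the ensemble tilted by $|X|^{-1}$.
The Cauchy-Schwarz inequality and (\ref{reverse}) for the tilted ensemble give
\begin{equation}\label{charf}
 |\E e^{iS}|=\frac{|\E'X|}{\E'|X|}\ge\frac{|\E'X|}{(\E'|X|^2)^{1/2}}\ge e^{-\sigma^2/2}.
\end{equation}

We convert (\ref{charf}) into a variance bound with the aid of a zero-free strip. The use of such strips
to control cumulants is in the spirit of \cite{MS}. Since $\int|p_z-p_w|\,dx<2\pi$, Proposition
\ref{prop:LY} shows that $\Lambda$ has an analytic continuation to a strip $|\Im t|<1+\delta$
with $\delta>0$. Since $S$ is bounded, $\Re\Lambda(t)\le C|t|$ in the strip and $|\Lambda(t)|\le C|t|$
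on $\R$. By the Borel-Carath\'eodory inequality, $\Lambda$ and $\Lambda'$ grow at most linearly
in $|\Im t|\le1$.

If $F$ is analytic and of polynomial growth in $|\Im t|\le1/2$, then
\[ F'(0)=\frac1i\int_\R\left(F\Big(t+\frac i2\Big)-F\Big(t-\frac i2\Big)\right)\ell(t)\,dt,
 \qquad\ell(t)=\frac{\pi}{2\cosh^2\pi t}. \]
This is the residue theorem for $\pi^2F(t)/\sinh^2\pi t$. Applying it twice we obtain
\[ \Lambda''(0)=\int_\R\big(2\Lambda(t)-\Lambda(t+i)-\Lambda(t-i)\big)(\ell*\ell)(t)\,dt . \]
The expression in parentheses equals $-2\log|\E_te^{iS}|$, where $\E_t$ refers to the ensemble tilted by
$e^{tS}$. By (\ref{charf}) for that ensemble it is at most $\sigma^2$. Since $\ell*\ell$ is a
probability density, we get $\Var S=\Lambda''(0)\le\sigma^2$. This completes the proof of
Theorem \ref{thm:conc}. \qed

\subsection{Proof of Corollary \ref{cor:lin}}
By H\"older's inequality, subgaussian parameters are subadditive under sums and integrals. We will use this
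several times. We may assume that $f$ is real, and by affine invariance that $x=0$ and $\eta=1$.

Let $\tilde f(u+iy)=(f(u)+iyf'(u))\chi(y)$, where $\chi$ is a smooth cutoff function equal to $1$ near $0$.
The Cauchy-Pompeiu formula gives
\[ \sum_jf(x_j)=-\frac1\pi\int_\C\bar\partial\tilde f(z)\,G(z)\,d^2z . \]
Since $\int|\bar\partial\tilde f|\,|\Im z|^{-1}d^2z\le C(\|f\|_1+\|f'\|_1+\|f''\|_1)$, the corollary follows
from Theorem \ref{thm:conc}(a). \qed

\section{The distortion estimate}\label{sec:koebe}

By Lemma \ref{lem:conj} there is an analytic branch of $\log R$ on $\HH\times\HH$ that vanishes on the
diagonal. On the diagonal we have $\partial_z\log R=-\partial_w\log R=\E G$. The next result says that
these relations remain approximately true at any distance from the diagonal.

\begin{prop}\label{prop:koebe}
For every polynomial ensemble and all $z,w\in\HH$,
\begin{align}
 |\partial_z\log R(z,w)-\E G(z)|&\le\frac{7}{2\Im z},\label{koebe1}\\
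 |\partial_w\log R(z,w)+\E G(w)|&\le\frac{7}{2\Im w}.\label{koebe2}
\end{align}
\end{prop}

\begin{proof}
Fix $z$ and consider
\[ F(w)=\partial_z\log R(z,w)+\frac{1}{w-z},\qquad w\in\HH\setminus\{z\}. \]
Let $z_1,z_2\to z$ in (\ref{fay}) with $k=2$. For distinct $w_1,w_2\in\HH\setminus\{z\}$ we obtain
\begin{equation}\label{confluent}
 \E\,\frac{D(z)^2}{D(w_1)D(w_2)}
 =R(z,w_1)R(z,w_2)\,\frac{F(w_1)-F(w_2)}{(w_1-z)^{-1}-(w_2-z)^{-1}} .
\end{equation}
The left-hand side has the form considered in Proposition \ref{prop:LY}, with
\[ \phi'=(2p_z-p_{w_1})-p_{w_2}. \]
Use the coordinate $\zeta=(w-z)/(w-\bar z)$, which maps $\HH$ onto the unit disk. If
$|\zeta(w_1)|<1/3$, then by (\ref{harnack}) the function $\phi'$ is the difference of two positive functions
with integral $\pi$. Hence $\int|\phi'|\,dx<2\pi$, and (\ref{confluent}) is not zero. We conclude that
\begin{equation}\label{univalent}
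 F(w_1)\ne F(w_2)\qquad\text{if }|\zeta(w_1)|<\tfrac13\text{ and }w_2\ne w_1 .
\end{equation}

Now $(w-z)^{-1}=(\zeta^{-1}-1)/(2i\Im z)$, so that
\[ 2i\Im z\,\big(F(w)-\E G(z)\big)+1=\frac1\zeta+b(\zeta), \]
where
\[ b(\zeta)=2i\Im z\,\big(\partial_z\log R(z,w)-\E G(z)\big) \]
is analytic in the unit disk and $b(0)=0$. We use the following form of Koebe's theorem \cite[Chapter 1]{Po1}.
If $u+O(1/u)$ is univalent for $|u|>1$, then every value that it omits has modulus at most $2$.

By (\ref{univalent}), the function $\zeta^{-1}+b(\zeta)$ is univalent for $|\zeta|<1/3$. Its values for
$1/3\le|\zeta|<1$ are omitted there. Taking $u=1/(3\zeta)$ we find that
\[ |\zeta^{-1}+b(\zeta)|\le6,\qquad\tfrac13\le|\zeta|<1 . \]
The maximum principle gives $|b|\le7$, which is (\ref{koebe1}).

For (\ref{koebe2}) we fix $w$, let $w_1,w_2\to w$ in (\ref{fay}), and use the function
$z\mapsto\partial_w\log R(z,w)+(z-w)^{-1}$. The only change in the argument is the sign of $\phi$.
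\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

\subsection{Proof of part (a)}
By dominated convergence, $(iH)^nR(z,iH)\to P(z)$ as $H\to+\infty$, uniformly for $z$ in compact sets.
By Lemma \ref{lem:conj} and Hurwitz's theorem, $P$ has no zeros in $\HH$. Since $P$ is a real polynomial,
its zeros are real. The estimate (\ref{PG}) is the limit of (\ref{koebe1}).

\subsection{Proof of part (b)}
In this proof $C_1,C_2,\dots$ are absolute constants. Put
\[ H=2n^{2K},\qquad\delta=\tfrac14n^{-K},\qquad\eta=\delta/n,\qquad N_P(z)=\sum_j\arg(z-\gamma_j). \]

We first compare $N$ and $N_P$ at $iH$. By Markov's inequality we have $\sum_j|x_j|\le H$ with probability
at least $1-\frac12n^{-K}$. On this event $|N(iH)-n\pi/2|\le1$. Let $u_j=\gamma_j/H$. From (\ref{PG}) and
$|iH\,\E G(iH)-n|\le\E\sum_j|x_j|/H\le1$ we get
\[ \left|\sum_j\frac{u_j^2+iu_j}{1+u_j^2}\right|=\left|iH\frac{P'(iH)}{P(iH)}-n\right|\le\frac92 . \]
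Since $|\arctan u-u/(1+u^2)|\le\pi u^2/(1+u^2)$, it follows that
\[ |N_P(iH)-n\pi/2|=\Big|\sum_j\arctan u_j\Big|\le C_1 . \]

Next let $z=y+i\eta$ with $y\in\delta\mathbb Z\cap[-2H,2H]$. The hyperbolic distance $d$ from $z$ to $iH$
is at most $\log(H/\eta)+2\le C_2K\log n$. Integration of (\ref{PG}) along the geodesic gives
\[ \big|\E\big(N(z)-N(iH)\big)-\big(N_P(z)-N_P(iH)\big)\big|\le\tfrac72d . \]
We have $\sigma(z,iH)^2=2\log\cosh(d/2)\le d$. So by Theorem \ref{thm:conc}(b), the probability that
$N(z)-N(iH)$ deviates from its mean by more than $t$ is at most $2e^{-t^2/(2d)}$. There are at most
$33n^{3K}$ values of $y$. Taking $t=C_3K\log n$ we find that, with probability at least $1-n^{-K}$,
all $|x_j|\le H$ and
\begin{equation}\label{gridbound}
 |N(y+i\eta)-N_P(y+i\eta)|\le C_4K\log n\qquad\text{for all these }y.
\end{equation}

It remains to remove the smoothing. Since $\eta/\delta=1/n$,
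\[ \#\{j:x_j\ge y+\delta\}-1\le\pi^{-1}N(y+i\eta)\le\#\{j:x_j>y-\delta\}+1, \]
and likewise for the $\gamma_j$. Given $k$, choose $y$ in the grid with
$x_{(k)}-2\delta\le y\le x_{(k)}-\delta$. If $m\ge C_4K\log n+2$, then (\ref{gridbound}) gives
\[ n-k+1\le\#\{j:\gamma_j>x_{(k)}-3\delta\}+m . \]
Hence $\gamma_{k+m}>x_{(k)}-3\delta$. This is the upper bound in (\ref{rigid}), and the lower bound follows
in the same way. \qed

\section{Limits of polynomial ensembles}\label{sec:limits}

\subsection{Admissible functions}
Following Aizenman and Warzel \cite{AW}, we describe a point process by a random Herglotz function. Let
$\cH$ be the set of analytic functions $\cG$ on $\C\setminus\R$ with $\cG(\bar z)=\overline{\cG(z)}$ and
$\Im\cG\le0$ on $\HH$. It carries the topology of locally uniform convergence.

We recall some standard facts. The sets $\{|\cG(i)|\le C\}$ are compact, and
\begin{equation}\label{pick}
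 |\cG'(z)|\le\frac{|\Im\cG(z)|}{\Im z},\qquad z\in\HH .
\end{equation}
The measure $\lim_{\eta\downarrow0}-\pi^{-1}\Im\cG(x+i\eta)\,dx$ depends continuously on $\cG$ in the
vague topology. The functions for which this measure is integer valued form a closed subset $\cH_0$. They are
meromorphic in $\C$ with nonnegative integer residues. For $\cG\in\cH_0$ and $w\notin\R$, the function
\[ \cD(z,w)=\exp\int_w^z\cG(u)\,du \]
is entire in $z$ and depends continuously on $\cG$.

The modulus $|\cD(z,w)|$ does not change if $z$ or $w$ is conjugated, and it increases with $|\Im z|$.
So for $(z,w)$ in a compact subset of $\C\times(\C\setminus\R)$ we have
\begin{equation}\label{Dbound}
 |\cD(z,w)|\le\exp\int_\Gamma|\cG(u)|\,|du|,
\end{equation}
where $\Gamma$ is a segment in a fixed compact subset of $\HH$.

\begin{defin}
A random element $\cG$ of $\cH_0$ is \emph{admissible} if the following hold, with $r=\E\cD$.
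\begin{itemize}
\item $\E e^{t|\cG(z)|}$ is locally bounded on $\HH$ for every $t>0$.
\item The identity (\ref{fay}) holds with $\cD(z_a,w_a)$ and $r$ in place of $D(z_a)/D(w_a)$ and $R$.
\item For $z,w\in\HH$,
\begin{equation}\label{koebelimit}
 |\partial_zr(z,w)-r(z,w)\,\E\cG(z)|\le\frac{7}{2\Im z}\,|r(z,w)|.
\end{equation}
\end{itemize}
\end{defin}

\begin{lem}\label{lem:compact}
Let $G_n$ and $R_n$ belong to a sequence of polynomial ensembles for which $\E G_n(i)$ is bounded. Then the
sequence $G_n$ is tight in $\cH_0$, and all its limit points are admissible. Along a convergent subsequence,
$R_n\to r$ and $\E G_n\to\E\cG$ locally uniformly, and all correlation measures converge vaguely.
\end{lem}

\begin{proof}
Since $\E G_n\in\cH$, these functions are locally bounded on $\HH$. By Theorem \ref{thm:conc}(a), the same is true of
$\E e^{t|G_n(z)|}$. This gives tightness. By (\ref{Dbound}), all moments of the ratios are bounded as well, so we can
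pass to the limit in (\ref{fay}) and (\ref{koebe1}). The number of points in a bounded interval is at most a
constant times $|\Im G_n(i)|$. Thus it has bounded moments, and the correlation measures converge.
\end{proof}

\begin{lem}\label{lem:sine}
Let $\cG$ be admissible. Suppose that for arbitrarily small real $s\ne0$,
\begin{equation}\label{invariance}
 r(\bar w+s,w+s)=r(\bar w,w)\qquad\text{for all }w\in\HH .
\end{equation}
Then $\E\cG$ is equal to a constant $\kappa-i\pi\rho$ on $\HH$, with $\kappa\in\R$, and the poles of $\cG$ form a
sine process with intensity $\rho$.
\end{lem}

\begin{proof}
An analytic function on $\C\times\HH$ that vanishes for $z=\bar w$ is identically zero. So (\ref{invariance}) gives
$r(z+s,w+s)=r(z,w)$ on $\C\times\HH$. Letting $s\to0$ we get $(\partial_z+\partial_w)r=0$. Hence
$r(z,w)=h(z-w)$ for $w\in\HH$, where $h$ is entire and $h(0)=1$. In particular $\E\cG(w)=h'(0)$ is a constant
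$\kappa-i\pi\rho$.

Now put $z=w+u$ in (\ref{koebelimit}) and let $\Im w\to\infty$ with $u$ fixed. We find $h'(u)=h'(0)h(u)$, so that
\[ r(z,w)=e^{(\kappa-i\pi\rho)(z-w)},\qquad w\in\HH . \]
If $\rho=0$, then $\Im\cG=0$ almost surely and there are no poles. So let $\rho>0$. Subtracting $\kappa$ from
$\cG$ does not affect its poles or its admissibility, and we may assume $\kappa=0$.

The law of an admissible function is determined by $r$. Indeed, (\ref{fay}) expresses $\E\prod_a\cD(z_a,w_a)$
in terms of $r$. Differentiation at $z_a=w_a$ gives all joint moments of the values of $\cG$ on $\C\setminus\R$,
and these values have exponential moments.

By (\ref{cauchy}) and Lemma \ref{lem:compact}, the Cauchy ensembles with $L=n/(\pi\rho)$ have an admissible limit
with $r(z,w)=e^{-i\pi\rho(z-w)}$ for $w\in\HH$. This limit therefore has the same law as $\cG$, and its poles form the sine
process with intensity $\rho$.
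\end{proof}

\subsection{Proof of Theorem \ref{thm:sine}}
Sine processes are translation invariant. Conversely, suppose that the polynomial ensembles $\cX_n$, regarded
as counting measures, converge to a translation invariant $\cX$. We do not know that $\E G_n(i)$ is bounded, and so we
have to remove the contribution of the distant points.

For $f\in C_c^2(\R)$ the variables $\int f\,d\cX_n$ are tight, and by Corollary \ref{cor:lin} they are uniformly
subgaussian. Hence their means and exponential moments converge. It follows that $\cX$ satisfies the conclusion of
Corollary \ref{cor:lin}, and that $\E\cX=\rho\,dx$ with $\rho<\infty$.

Let $\chi:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $L$ a power of
$2$ put
\[ \cG^L(z)=\int\frac{\chi(x/L)}{z-x}\,d\cX(x), \]
and define $\cG_n^L$ in the same way from $\cX_n$. For $|z|\le L/2$ the difference $\cG^{2L}(z)-\cG^L(z)$ is analytic.
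By Corollary \ref{cor:lin} it is subgaussian with parameter $O(1/L)$. Its mean is $O(|z|/L)$ because $\chi$ is
even. Therefore $\cG^L$ converges almost surely to a function $\cG\in\cH_0$ whose measure is $\cX$. The
exponential moments of $\cG^L$ are locally bounded on $\HH$, uniformly in $L$.

Replacing $\chi(x/L)$ by $\chi((x-s)/L)$ changes $\cG^L(z)$ by $O(1/L)$ in $L^1$, for fixed $z$ and $s$. So the law of $\cG$ is
invariant under real translations, and (\ref{invariance}) holds.

It remains to check that $\cG$ is admissible. Summing over dyadic scales we see that $G_n-\cG^L_n$ is
subgaussian with parameter $O(1/L)$ for $|z|\le L/2$, uniformly in $n$. Let $e_n$ be its mean. For
$|z|,|w|\le L/2$ and $w\notin\R$ we have
\begin{equation}\label{gauge}
 \frac{D_n(z)}{D_n(w)}\exp\left(-\int_w^ze_n\right)=e^{Y_n}\exp\int_w^z\cG^L_n ,
\end{equation}
where $Y_n$ is centered and subgaussian with parameter $O(|z-w|/L)$. The deterministic factor on the left
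is of the form $a(z)/a(w)$. So the variables (\ref{gauge}) and their means still satisfy (\ref{fay}). They also satisfy
(\ref{koebelimit}), with $\E\cG_n^L=\E G_n-e_n$ in place of $\E\cG$.

Let $n\to\infty$ and then $L\to\infty$. By (\ref{Dbound}) the joint moments of the variables (\ref{gauge})
converge, locally uniformly, to those of $\cD(z,w)$. Thus $\cG$ is admissible, and Lemma \ref{lem:sine}
completes the proof. \qed

\section{Decay of correlations}\label{sec:decay}

In this section and the next, $\mathcal O$ stands for either of the two observables
\begin{equation}\label{obs}
 \mathcal O(z)=(\Im z)\,G(z)\qquad\text{or}\qquad\mathcal O(z)=B(z).
\end{equation}

\begin{prop}\label{prop:decay}
There is an absolute constant $c\in(0,1)$ with the following property. For every compact interval $J$ there is a
constant $C_J$ such that, for every polynomial ensemble and $0<\eta\le1/2$,
\[ \int_J\int_J\big|\Cov(\mathcal O(x+i\eta),\mathcal O(y+i\eta))\big|\,dx\,dy\le C_J\,\eta^{2c}. \]
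\end{prop}

The proof uses Makarov's inequality \cite{Mak}, \cite[Theorem 8.9]{Po2}. If $b$ is analytic in the unit disk,
$b(0)=0$, and $(1-|\zeta|^2)|b'(\zeta)|\le\beta$, then for $0<t<1$ and $k\ge0$,
\begin{equation}\label{makarov}
 \frac1{2\pi}\int_0^{2\pi}|b(te^{i\alpha})|^{2k}d\alpha\le k!\,\beta^{2k}\left(\log\frac1{1-t^2}\right)^k .
\end{equation}

\begin{lem}\label{lem:bloch}
There is an absolute constant $c_1>0$ such that, if $b$ is analytic on $\HH$ with $|b'(z)|\le7/\Im z$, then
for $0<\eta\le1/2$ the set
\[ \left\{x\in J:\ |b(x+i\eta)-b(i)|>\tfrac12\log(1/\eta)\right\} \]
has measure at most $C_J\eta^{c_1}$.
\end{lem}

\begin{proof}
In the coordinate $\zeta=(z-i)/(z+i)$, the function $b-b(i)$ satisfies (\ref{makarov}) with $\beta=14$. Take
$t=1-\eta$, and write $\Theta=\log(1/\eta)$. Summing over $k$ we see that the mean of
$\exp(|b-b(i)|^2/(2\beta^2\Theta))$ on the circle $|\zeta|=t$ is at most $2$. So the part of this circle
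where $|b-b(i)|>\Theta/4$ has relative measure at most $2e^{-\Theta/(32\beta^2)}$.

For $x\in J$, the image of $x+i\eta$ is at bounded hyperbolic distance from the point $t(x-i)/(x+i)$. So the
values of $b$ at the two points differ by a constant that depends only on $J$. The derivative of
$\arg((x-i)/(x+i))$ is bounded away from zero on $J$. This proves the lemma for small $\eta$, and for the
remaining $\eta$ we enlarge $C_J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $\Phi(z,w)=R(z,w)R(w,z)$, and take $z=x+i\eta$ and $w=y+i\eta$. By (\ref{covG}), (\ref{covB}),
(\ref{HB}) and $\Var\mathcal O\le1$,
\begin{equation}\label{covPhi}
 |\Cov(\mathcal O(z),\mathcal O(w))|\le\min\left(1,\ \frac{4\eta^2(1+|\Phi(z,w)|)}{|x-y|^2}\right).
\end{equation}

When we add (\ref{koebe1}) and (\ref{koebe2}), the terms with $\E G$ cancel. Thus $\log\Phi$ satisfies the
hypothesis of Lemma \ref{lem:bloch} in each variable. Since $\log\Phi(i,i)=0$, we can write
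\[ \log\Phi(z,w)=\big(\log\Phi(z,w)-\log\Phi(i,w)\big)+\big(\log\Phi(i,w)-\log\Phi(i,i)\big). \]
Apply the lemma to the first term for each fixed $w$, and then to the second term. It follows that
$|\Phi(z,w)|\le1/\eta$ outside a subset of $J^2$ of measure $O(\eta^{c_1})$. We also discard the set
$|x-y|<\eta^{1/4}$, which has measure $O(\eta^{1/4})$. On the rest of $J^2$ the bound (\ref{covPhi}) is
at most $8\eta^{1/2}$. The proposition follows with $2c=\min(c_1,1/4)$.
\end{proof}

\section{Proof of Theorem \ref{thm:univ}}\label{sec:univ}

Fix a sequence $\mathcal S$ of positive numbers $s$ that satisfy (\ref{movable}) and tend to $0$. For $s\in\mathcal S$
and $x\in I$ we write
\[ \ep=\ep(x)=\frac{s\,v(x)}{n}. \]

\subsection{The effect of the displacement}
\begin{lem}\label{lem:test}
Let $s\in\mathcal S$ and $K\ge1$. There is a constant $C$ such that, for all large $n$,
\begin{equation}\label{test}
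 \int_I\big|\E\,\mathcal O(x+\zeta)-\E\,\mathcal O(x+\zeta-\ep(x))\big|\,dx\le C\eta^c
\end{equation}
whenever $\eta=\Im\zeta\in[1/(Kn),1/2]$ and $|\Re\zeta|\le K\eta$.
\end{lem}

\begin{proof}
Choose a measurable function $a$ with $|a|=1$ so that the left-hand side of (\ref{test}) equals $\E S-\E S'$, where
\[ S=\int_Ia(x)\,\mathcal O(x+\zeta)\,dx,\qquad S'=\int_Ia(x)\,\mathcal O(x+\zeta-\ep(x))\,dx . \]
The map $x\mapsto x-\ep(x)$ is uniformly bi-Lipschitz for large $n$. So by Proposition \ref{prop:decay} both $S$ and
$S'$ have variance $O(\eta^{2c})$.

Let $S^s$ be the value of $S$ on the displaced configuration. We claim that
\begin{equation}\label{SsS}
 |S^s-S'|\le C\eta\log(1/\eta)
\end{equation}
for every configuration. Put $d_j=x+\zeta-\ep(x)-x_j$. Since $|\zeta|+\ep(x)\le C\eta\le C|d_j|$, we have
$|x-x_j|+\eta\le C|d_j|$. Furthermore,
\[ x+\zeta-\Big(x_j+\frac snv(x_j)\Big)=d_j-h_j,\qquad h_j=\frac sn\big(v(x_j)-v(x)\big), \]
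and $h_j$ is real with $|h_j|\le C|d_j|/n$. Therefore
\[ \eta\left|\frac1{d_j-h_j}-\frac1{d_j}\right|+|\arg(d_j-h_j)-\arg d_j|
 \le\frac{C\eta}{n(|x-x_j|+\eta)}. \]
Summation over $j$ and integration over $x\in I$ give (\ref{SsS}) for both observables.

Let the supremum in (\ref{movable}) be at most $1-3\delta$ for large $n$, where $\delta>0$. By Chebyshev's inequality
and (\ref{SsS}) there is a constant $C'$ such that
\[ \PP_n\big(|S-\E S|\le C'\eta^c\big)\ge1-\delta,\qquad
   \PP_n^s\big(|S-\E S'|\le C'\eta^c\big)\ge1-\delta . \]
If these two events were disjoint, then the supremum would be at least $1-2\delta$. So they intersect, and
$|\E S-\E S'|\le2C'\eta^c$.
\end{proof}

\subsection{Proof of part (a)}
The functions $m_n=\frac1n\E G$ converge locally uniformly on $\HH$ to $m(z)=\int(z-y)^{-1}d\mu(y)$. Fix one
$s\in\mathcal S$ and put
\[ \tilde m_n(x,\eta)=\frac1{\ep}\int_0^{\ep}m_n(x-u+i\eta)\,du . \]
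Then
\[ \partial_\eta\tilde m_n(x,\eta)=\frac{i}{s\,v(x)}\big(\E G(x+i\eta)-\E G(x+i\eta-\ep)\big). \]
By (\ref{test}) with the first observable, the norm of this function in $L^1(I)$ is $O(\eta^{c-1})$. Hence
\begin{equation}\label{cauchyL1}
 \int_I|\tilde m_n(x,\eta)-\tilde m_n(x,\eta')|\,dx\le C\eta^c,\qquad\frac1n\le\eta'\le\eta\le\frac12 .
\end{equation}
Letting $n\to\infty$ we see that $m(\cdot+i\eta)$ converges in $L^1(I)$, as $\eta\to0$, to a function $m_+$. By the Stieltjes
inversion formula, $\mu$ has the density $\rho=-\pi^{-1}\Im m_+$ in the interior of $I$. This proves (a).

It also follows from (\ref{cauchyL1}) that
\begin{equation}\label{meanconv}
 \tilde m_n(\cdot,\eta_n)\to m_+\quad\text{in }L^1(I)\qquad\text{if }\eta_n\to0\text{ and }\eta_n\ge1/n .
\end{equation}

\subsection{Proof of part (b)}
It is enough to show that every subsequence has a further subsequence along which (\ref{univ}) holds for
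almost every $x$. We use (\ref{meanconv}), and (\ref{test}) with the second observable. By a diagonal argument we can
arrange that, for almost every $x\in I$,
\begin{equation}\label{ae}
 \tilde m_n\Big(x,\frac1n\Big)\to m_+(x),\qquad
 \E B\Big(x+\frac wn\Big)-\E B\Big(x+\frac{w-sv(x)}n\Big)\to0 ,
\end{equation}
for all $s\in\mathcal S$ and all $w$ in a countable dense subset of $\HH$.

Fix such an $x$. The points $n(x_j-x)$ form a polynomial ensemble with the function
$G_n(z)=\frac1nG(x+z/n)$. By (\ref{ae}), the average of $\E G_n$ over a fixed horizontal segment with endpoint $i$
tends to $m_+(x)$. Harnack's inequality shows that $\Im\E G_n$ is bounded on this segment. Then (\ref{pick})
shows that $\E G_n(i)$ is bounded.

So Lemma \ref{lem:compact} applies. By the second relation in (\ref{ae}), every limit point $\cG$ satisfies
(\ref{invariance}) with the shifts $-sv(x)$, $s\in\mathcal S$. By Lemma \ref{lem:sine}, $\E\cG$ is constant,
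and by the first relation in (\ref{ae}) the constant is $m_+(x)$. Hence every limit point is the sine process with
intensity $\rho(x)$. The correlation measures converge by Lemma \ref{lem:compact}, and this is (\ref{univ}).

\subsection{Proof of part (c)}
By Theorem \ref{thm:conc}(a), $\xi_n(z)$ is centered and subgaussian with parameter $1/(2\Im z)$. So the sequence
$\xi_n$ is tight, and exponential moments pass to the limit.

We first show that $\E B$ tends to zero. Choose the subsequence so that, for almost every $x\in I$,
\begin{equation}\label{ae2}
 \tilde m_n(x,t\eta_n)\to m_+(x),\qquad\E B(x+\eta_nz)-\E B(x+\eta_nz-\ep)\to0 ,
\end{equation}
for all rational $t>0$, all $s\in\mathcal S$, and all $z$ in a countable dense subset of $\HH$. Fix such an $x$ with
$\rho(x)>0$. Since $\ep/\eta_n\to0$, the first relation, (\ref{pick}) and Vitali's theorem show that
$m_n(x+\eta_nz)\to m_+(x)$ locally uniformly in $z\in\HH$. For $z'=x+\eta_nz$ we have
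\[ B(z'-\ep)=B(z')\exp\left(-2i\int_0^\ep\Im G(z'-u)\,du\right). \]
The mean of the integral tends to $-\pi sv(x)\rho(x)$, and its variance is $O(\ep^2/\eta_n^2)$. So the second
relation in (\ref{ae2}) gives $(1-e^{2\pi isv(x)\rho(x)})\,\E B(z')\to0$. Taking $s$ small we obtain
\begin{equation}\label{Bzero}
 \E B(x+\eta_nz)\to0 .
\end{equation}

Next we normalize the characteristic polynomial. For $z\in\HH$ let $\Xi_n(z)=\int_i^z\xi_n$ and
\[ \hat D_n(z)=\frac{D(x+i\eta_n)}{|D(x+i\eta_n)|}\,e^{\Xi_n(z)},\qquad\hat D_n(\bar z)=\overline{\hat D_n(z)} . \]
This differs from $D(x+\eta_nz)$ by a random constant factor and a deterministic function of $z$. So (\ref{fay})
holds for $\hat D_n$ and $\hat R_n(z,w)=\E[\hat D_n(z)/\hat D_n(w)]$ at nonreal points. The functions $\hat R_n$
are locally bounded, and $|\hat R_n(z,\bar z)|=|\E B(x+\eta_nz)|$. By (\ref{Bzero}), Montel's theorem and the identity theorem,
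$\hat R_n(z,\bar w)\to0$ for all $z,w\in\HH$.

Let $\xi$ be a limit point, let $\Xi(z)=\int_i^z\xi$, and put $Y=\sum_a(\Xi(z_a)-\Xi(w_a))$ with $z_a,w_a\in\HH$.
Apply (\ref{fay}) to the points $z_a,\bar z_a$ and $w_a,\bar w_a$. In the limit the matrix on the right is block diagonal.
Using (\ref{fay}) for each block and the formula for Cauchy's determinant, we find
\begin{equation}\label{factor}
 \E|e^Y|^2=|\E e^Y|^2\prod_{a,b}\frac{(z_a-\bar w_b)(w_a-\bar z_b)}{(z_a-\bar z_b)(w_a-\bar w_b)} .
\end{equation}
By continuity the points need not be distinct.

Let $X=\sum_ac_a\xi(w_a)$ with $c_a\in\C$, and let $\la\in\C$. In (\ref{factor}) take $k$ copies of each pair
$(w_a+\la c_a/k,\,w_a)$, and let $k\to\infty$. The result is
\[ \E e^{2\Re\la X}=|\E e^{\la X}|^2\exp\left(-|\la|^2\sum_{a,b}\frac{c_a\bar c_b}{(w_a-\bar w_b)^2}\right). \]
So the entire function $\la\mapsto\E e^{\la X}$ has no zeros. Its order is at most $2$ and $\E X=0$. By Hadamard's
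theorem it equals $e^{\alpha\la^2}$ for some $\alpha\in\C$. It follows that $X$ is Gaussian. Hence $\xi$ is
Gaussian, and the first formula in (\ref{mesocov}) holds.

The second formula comes from a computation that is familiar from the dispersionless KP hierarchy \cite{TT}. Put
\[ \cE(z,w)=(z-w)\exp\E\,\Xi(z)\Xi(w),\qquad\cE_{ab}=\cE(z_a,z_b). \]
Use (\ref{fay}) with $k=2$ and $(w_1,w_2)=(z_3,z_4)$, all four points being in $\HH$. After evaluation of the
Gaussian expectations it becomes
\[ \cE_{12}\,\cE_{43}=\cE_{14}\,\cE_{23}-\cE_{13}\,\cE_{24}. \]
Fix $z_3\ne z_4$ and let $\omega(z)=\cE(z,z_4)/\cE(z,z_3)$. Then
$\cE_{12}=(\omega(z_1)-\omega(z_2))\,\cE_{13}\cE_{23}/\cE_{43}$. Since $\cE$ vanishes only on the diagonal,
$\omega$ is univalent. Taking $\partial_{z_1}\partial_{z_2}\log$ of both sides gives the second formula in
(\ref{mesocov}). This completes the proof of Theorem \ref{thm:univ}. \qed

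\appendix

\section{Proof of Corollary \ref{cor:ex}}\label{app}

For (i)--(iii) we take a smooth function $v$ that is positive on $I$ and supported in a small neighborhood of $I$.
Fix $s>0$, and let $T_\pm(x)=x\pm\frac snv(x)$ act on each coordinate. For large $n$ these maps are diffeomorphisms.
The use of two opposite displacements is borrowed from proofs of the Mermin-Wagner theorem, see \cite{Pf}.

\begin{lem}\label{lem:MW}
Suppose that $\PP_n$ has a density $p_n$, and that there is $c_0>0$ such that for all large $n$,
\begin{equation}\label{midconvex}
 p_n(T_+x)\,p_n(T_-x)\ge c_0\,p_n(x)^2,\qquad x\in\R^n .
\end{equation}
Then {\rm(\ref{movable})} holds for this $s$.
\end{lem}

\begin{proof}
The image of $\PP_n$ under $T_\pm^{-1}$ has the density
\[ p^\pm(x)=p_n(T_\pm x)\prod_j\Big(1\pm\frac snv'(x_j)\Big). \]
For large $n$ we have $p^+p^-\ge c_0p_n^2/2$. By Markov's inequality, $p^-\le2p_n$ with $\PP_n$-probability at least
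$1/2$, and then $p^+\ge c_0p_n/4$. So $\int\min(p_n,p^+)\,dx$ is bounded away from zero. The total variation distance
does not change when we apply $T_+$ to both measures, and the lemma follows.
\end{proof}

The property (\ref{midconvex}) makes sense for any sequence of nonnegative functions. It is preserved under finite products.
By the Cauchy-Schwarz inequality it is also preserved under integration over a parameter, if $c_0$ does not depend on the
parameter. It holds for the following three kinds of factors.
\begin{itemize}
\item A product of the numbers $|x_i-x_j|$, or of the numbers $|x_i^\theta-x_j^\theta|$, over any set of pairs $i<j$.
For each pair, (\ref{midconvex}) holds with the constant $1-O(n^{-2})$. Indeed, in the variable $x$ or $x^\theta$ the
maps $T_\pm$ have the form $\mathrm{id}\pm n^{-1}\tilde v+O(n^{-2})$ in the Lipschitz norm.
\item The product $\prod_je^{-nV(x_j)-V_0(x_j)}$. For each $j$, (\ref{midconvex}) holds with the constant $1-O(n^{-1})$.
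\item Any function that is log-convex on the segment from $T_-x$ to $T_+x$, since $x$ is the midpoint.
\end{itemize}

The eigenvalue density of (\ref{source}) is proportional to
\[ \Delta(x)^2\prod_je^{-nV(x_j)}\int_{U(n)}e^{n\sum_jx_j(U^*AU)_{jj}}\,dU . \]
In the two-matrix model we take $A=\tau M_2$ and also integrate over $M_2$. This proves (i). The density in (ii) is a product
of factors of the first two kinds.

For (iii) we use the formulas in \cite{Kui}. The density of an Angelesco ensemble is the product of $|\Delta(x)|$, the moduli of the
Vandermonde determinants of the points in the separate intervals, and the weights. The density of a Nikishin ensemble with
first weight $W_1$ has the form
\[ \Delta(x)^2\prod_jW_1(x_j)\int\prod_{j,k}|x_j-y_k|^{-1}\,d\mathsf m(y), \]
where $\mathsf m$ is a positive measure and the $y_k$ lie in an interval that is disjoint from the first one. The integrand is
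log-convex in $x$. The maps $T_\pm$ keep every point in its interval, so (\ref{midconvex}) holds in both cases.

Finally consider (iv). The squared singular values of $Y_1X$ are the eigenvalues of a correlated complex Wishart matrix, which form a
polynomial ensemble. Multiplication by an independent Ginibre matrix preserves this property \cite{KS}. Take $v(x)=x$. Then the
displacement amounts to multiplying $Y_r$ by $(1+s/n)^{1/2}$. The Hellinger affinity of the two laws of $Y_r$ is
\[ \left(\frac{2\sqrt{1+s/n}}{2+s/n}\right)^{n^2}\longrightarrow e^{-s^2/8}>0 . \]
Hence their total variation distance stays away from $1$, and (\ref{movable}) holds. \qed

\end{document}
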